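\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
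\newcommand{\MM}{\mathfrak M}
\newcommand{\e}{\varepsilon}

\title{Projective moduli spaces of stable foliated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact moduli spaces for foliated varieties of adjoint general type, in every dimension and rank, with no assumption on the leaves. For an irrational parameter $t\in(0,1)$, semi-log canonical adjoint foliated structures with $(1-t)K_X+tK_{\F}$ ample form a separated Deligne--Mumford stack. We prove stable reduction over bases of any dimension, and show that every irreducible component meeting the klt locus is proper and has a projective coarse moduli space. The main tool is a bound for the asymptotic base locus of $K_{\F}$ in terms of log discrepancies.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Canonical models of varieties of general type have moduli spaces, and these become projective once semi-log canonical (slc) limits are added \cite{Kol23,Fuj18,KP17}. The construction relies on resolution of singularities, the Minimal Model Programme (MMP) and the positivity of direct images.

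For a foliation $\F$ on a variety $X$, the canonical ring need not be finitely generated \cite{McQ08}. One therefore polarises by an adjoint divisor
\[
K^{[t]}_{X,\F}:=(1-t)K_X+tK_{\F},\qquad 0<t<1,
\]
following \cite{PS19,SS23}. The MMP for these divisors is known for algebraically integrable foliations \cite{CHL24,CHL25} and in corank one on threefolds \cite{MV26}. Algebraic integrability is neither open nor closed in families, so a moduli theory has to include transcendental leaves. Spicer, Svaldi and Velazquez \cite{SSV25} constructed a moduli stack of foliated surfaces and proved the valuative criterion of properness for normal generic fibres. They left open whether the limits of a bounded family are bounded, and whether the moduli spaces are projective. They also pointed out that the lack of an MMP and of resolution of singularities for foliations confines the theory to surfaces.

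\begin{question}\label{q:main}
Do foliated varieties of adjoint general type, of arbitrary dimension and rank, have projective moduli spaces?
\end{question}

We give a positive answer, one irreducible component at a time. The objects are as follows (see Definition \ref{def:family} for details and for families).

\begin{definition}
A \emph{$t$-stable foliated variety} is a projective slc variety $X$ with a possibly non-saturated foliation $\Omega^r_X\to\OO_X(K_{\F})$, such that $K_{\F}$ is $\Q$-Cartier, $K^{[t]}_{X,\F}$ is ample, and all mixed log discrepancies are non-negative. It is \emph{klt} if $X$ is klt.
\end{definition}

Let $\MM_{n,r,t}$ be the moduli stack of these objects in dimension $n$ and rank $r$.

\begin{theorem}[See Theorems \ref{thm:stack} and \ref{thm:projective}]\label{thm:main}
Let $t\in(0,1)$ be irrational. Then $\MM_{n,r,t}$ is a separated Deligne--Mumford stack, locally of finite type over $\C$. The closure of any finite type substack of the klt locus is proper and has a projective coarse moduli space. In particular, this holds for every irreducible component of $\MM_{n,r,t}$ that contains a klt object.
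\end{theorem}

Properness comes from a stable reduction theorem. We need bases of arbitrary dimension, because the valuative criterion alone does not bound the limits.

\begin{theorem}[See Theorem \ref{thm:reduction}]\label{thm:reduction-intro}
Let $t$ be irrational. A klt $t$-stable foliated variety over a finitely generated field $K\supset\C$ extends to a family of $t$-stable foliated varieties over a smooth projective model of a finite extension of $K$.
\end{theorem}

The irrationality of $t$ ensures that $K_X$ and $K_{\F}$ both remain $\Q$-Cartier in the limit. The stability condition of \cite{SSV25} corresponds to letting $t$ tend to $1$, while ours fixes $t$, so the two stacks are not identical for surfaces.

A log canonical foliation on a projective manifold with $K^{[t]}_{X,\F}$ big has a klt $t$-stable model, by Theorem \ref{thm:ample}. The classical parameter spaces are also covered, since a foliation of rank $r$ and degree $d$ on $\PP^n$ has canonical sheaf $\OO(d-r)$.

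\begin{corollary}
Let $t\in(0,1)$ be irrational with $t(d-r)>(1-t)(n+1)$. The log canonical foliations of rank $r$ and degree $d$ on $\PP^n$, up to projective equivalence, have a projective compactification by $t$-stable foliated varieties.
\end{corollary}

The proofs start from Theorem \ref{thm:positivity}. In its simplest form it says that if $(X,\Gamma)$ is log canonical and $K_X+\Gamma$ is nef, then $K_{\F}+\Gamma$ is pseudo-effective and
\[
\sigma_E(K_{\F}+\Gamma)\le A_X(E)-A_{X,\F}(E)
\]
for every divisor $E$ over $X$. Here $\sigma_E$ is the asymptotic order of vanishing, and $A_X$, $A_{X,\F}$ are the ordinary and foliated log discrepancies. Pseudo-effectivity goes back to Campana--P\u aun \cite{CP19}, and non-negativity of the right-hand side to \cite{GKKP11}. We prove the inequality by applying the Bochner formula to the solution of a Monge--Amp\`ere equation, as in the semistability theorems of Enoki and Guenancia \cite{Gue16}. The equation is solved on special Fujita approximations, in the sense of Li and Trusiani \cite{Li21,Tru26}.

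This inequality lets us replace adjoint foliated divisors by ordinary klt pairs, so that \cite{BCHM10} gives ample models. Combined with Xu's theorem \cite{Xu20}, it also shows that adjoint thresholds are computed by divisors. We then show that these thresholds cannot accumulate from below, which yields log canonical models and replaces resolution of singularities. For algebraically integrable foliations the ascending chain condition is proved in \cite{CLSV26}. Our induction follows the pattern of \cite{HMX14} and uses Birkar's theorems. It ends with Jiang's principle that lower bounds on the $\alpha$-invariant and the volume give boundedness \cite{Jia20}, which is applied to adjoint Fano foliated structures in \cite{Pap26}. Finally, we follow Karu \cite{Kar00} for properness and Koll\'ar \cite{Kol90} for projectivity.

We do not bound the number of components, and the following remains open.

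\begin{question}
Do only finitely many components of $\MM_{n,r,t}$ contain klt objects of a given volume $(K^{[t]}_{X,\F})^n$?
\end{question}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} introduces Pfaff fields and adjoint structures. Section \ref{sec:positivity} proves the inequality above. Ample models are constructed in Section \ref{sec:ample} and log canonical models in Section \ref{sec:lc}. Section \ref{sec:stack} constructs the moduli stack, Section \ref{sec:reduction} proves Theorem \ref{thm:reduction-intro}, and Section \ref{sec:projective} completes the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$ and use the terminology of \cite{KM98,Kol13}.

\subsection{Asymptotic orders of vanishing}
Let $X\to U$ be a projective morphism of quasi-projective varieties with $X$ normal, and let $D$ be $\R$-Cartier and pseudo-effective over $U$. For a valuation $v$ put
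\[
\sigma_v(D):=\sup_{P\text{ ample}/U}\ \inf\{v(D')\mid 0\le D'\sim_{\R,U}D+P\}.
\]
Let $\mu\colon Y\to X$ be projective and birational, and let $C$ be exceptional, of any sign. If $\mu^*D+C$ is pseudo-effective, then pushing forward effective divisors shows that $D$ is pseudo-effective and
\begin{equation}\label{eq:push}
\sigma_v(\mu^*D+C)\ge\sigma_v(D)+v(C).
\end{equation}
The log discrepancies of two klt sub-pairs on birational models of $X$, proper over $U$, are bounded by constant multiples of each other. We use this freely.

\begin{lemma}\label{lem:uniform}
Let $(X,\Delta)$ be klt, $D$ pseudo-effective and $P$ ample over $U$, and $\eta>0$. There is $0\le D'\sim_{\R,U}D+P$ with $\ord_ED'\le\sigma_E(D)+\eta A_{X,\Delta}(E)$ for all divisors $E$ over $X$.
\end{lemma}

\begin{proof}
Choose a $\Q$-divisor $D_1$ with $D_1-D$ and $P_1:=D+P-D_1$ ample, and pull back to a resolution $Y$. There is a divisor $Q$, independent of the divisible integer $m$, such that $\OO_Y(mD_1+Q)\otimes\mathcal J(\|mD_1\|)$ is generated over $U$. By subadditivity, $\ord_E\mathcal J(\|mD_1\|)\le m\sigma_E(D)$; see \cite[Chapter 11]{Laz04}. A general section therefore has order at most $m\sigma_E(D)+A_Y(E)$ along every $E$. Divide its divisor by $m$. The remaining class $P_1-Q/m$ is the sum of a semiample class and $1/m$ times a fixed effective divisor, so it suffices to take $m$ large.
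\end{proof}

\subsection{Pfaff fields}
Restricting a foliation to an invariant divisor forgets the normal direction and can destroy log canonicity. To retain that direction we allow torus bundles.

An \emph{orbifold pair} is a normal pair $(X,\Delta)$ with $K_X+\Delta$ $\Q$-Cartier and $\Delta=\sum(1-1/m_E)E$, where $m_E\in\Z_{>0}\cup\{\infty\}$. We write $A=A_{X,\Delta}$. Away from a subset of codimension two, taking $m_E$-th roots along the components with $m_E<\infty$ gives a smooth stack $\X$.

\begin{definition}
A \emph{Pfaff field} $(M,\xi)$ on $(X,\Delta)$ consists of a principal $\G_m^c$-bundle $\mathcal P\to\X$ with $c\ge0$, a $\Q$-Cartier $\Q$-divisor $M$ on $X$ which is integral on $\X$, and a non-zero $\G_m^c$-invariant section
\[
\xi\in H^0\bigl(\mathcal P,\textstyle\bigwedge^rT_{\mathcal P}(-\log\lfloor\Delta\rfloor)\otimes\OO(M)\bigr).
\]
\end{definition}

Trivialise $\mathcal P$ generically, with fibre coordinates $z_i$. Let $E$ be a divisor over $X$, given at its generic point by $x_1=0$ in coordinates $x_1,\dots,x_n$. Let $\ell_E(\xi)\in\Z$ be the least order along $E$ of the coefficients of the rational multivector $\xi$ in the frame $x_1\partial_{x_1},\partial_{x_2},\dots,\partial_{x_n},z_i\partial_{z_i}$. This does not depend on the choices. We set
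\[
a(E):=-\ell_E(\xi)-\ord_EM,\qquad w(E):=A(E)-a(E),\qquad N:=M-K_X-\Delta.
\]
A foliation gives a Pfaff field on $(X,0)$ with $c=0$, $M=K_{\F}$ and $a=A_{X,\F}$. The field of top degree with $M=K_X+\Delta$ has $a=A$. We record some elementary properties.

\begin{enumerate}
\item[(P1)] If $E$ lies on $X$ and $m_E<\infty$, then $a(E)/A(E)$ is an integer at most $1$.
\item[(P2)] There is an effective Cartier divisor $D_0$ with $a(E)\ge-\ord_ED_0$ for all $E$. Indeed, pairing $\xi$ with a suitable wedge of forms $d\log f_i$ and $d\log z_i$ gives a function $g\ne0$, and $\ell_E(\xi)\le\ord_Eg$.
\item[(P3)] For a monomial valuation $v$ on a log smooth model, $\ell_v(\xi)$ is the value of $v$ on the fractional ideal of coefficients of $\xi$ in a logarithmic frame. So $a$ extends to quasi-monomial valuations and is rational piecewise linear on each cone.
\item[(P4)] Under a finite extension of function fields, $\ell_E(\xi)$ is multiplied by the ramification index.
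\item[(P5)] Let $\mu\colon Y\to X$ be projective and birational with $Y$ $\Q$-factorial. Let $\Sigma$ be a reduced divisor containing all exceptional divisors. The formulas
\[
K_Y+\Delta_Y=\mu^*(K_X+\Delta)+\sum_{E\subset\Sigma}A(E)E,\qquad M_Y=\mu^*M+\sum_{E\subset\Sigma}a(E)E
\]
define an orbifold pair and a Pfaff field on it, the \emph{transform along $\Sigma$}. The torus bundle is extended arbitrarily across $\Sigma$. Unless stated otherwise, $\Sigma$ is the exceptional divisor. Pfaff fields also push forward under birational contractions to $\Q$-factorial varieties, and remain Pfaff fields if components of $\lfloor\Delta\rfloor$ are dropped.
\item[(P6)] Suppose $a(E)=0$. Rescale by a rational function so that $\ord_EM=\ell_E(\xi)=0$. Then $\xi$ restricts to a non-zero invariant multivector $\xi_E$ on $E\times\G_m^{c+1}$, the new torus direction being $x_1\partial_{x_1}$. A divisor $F$ over $E$ has the form $\{x_1=x_2=0\}$ on a suitable model. Let $v_k$ be the monomial valuation with weights $(k,1)$ in $(x_1,x_2)$. Expanding the coefficients in powers of $x_1$ gives
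\[
a(v_k)=-\ell_F(\xi_E)-\ord_F(M|_E)\qquad\text{for }k\gg0.
\]
\end{enumerate}

\subsection{Adjoint structures}
An \emph{adjoint structure} on $(X,\Delta)$ is a finite collection of Pfaff fields $(M_j,\xi_j)$ with real weights $t_j>0$ of sum $1$. We denote it by its divisor $L=\sum t_jM_j$, and put $a_L=\sum t_ja_j$. For $L=K^{[t]}_{X,\F}$ this is the mixed log discrepancy of \cite{CHL25,Pap26}. For $0\le\e\le1$ we have the adjoint structure
\[
L_\e:=(1-\e)L+\e(K_X+\Delta).
\]
If $B\ge0$ is $\R$-Cartier, we put $a_{L+B}(E)=a_L(E)-\ord_EB$. We call $L+B$ \emph{lc} if $a_{L+B}\ge0$. We call it \emph{uniformly klt} if $(X,\Delta)$ is klt and $a_{L+B}\ge\kappa A$ for some $\kappa>0$.

\section{Positivity of Pfaff fields}\label{sec:positivity}

In this section we bound the asymptotic base locus of a Pfaff field. A \emph{projective orbifold} is a smooth proper Deligne--Mumford stack with trivial generic stabiliser and projective coarse space.

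\subsection{Special Fujita approximations}
For manifolds, the next lemma is a theorem of Trusiani \cite{Tru26}. We need it for orbifolds, and derive it from \cite{BCHM10}.

\begin{lemma}\label{lem:fujita}
Let $D$ be a big $\R$-divisor on a projective orbifold $\Y$ of dimension $n$. There are representable birational morphisms $\pi_k\colon\W_k\to\Y$ of projective orbifolds, and decompositions $\pi_k^*D=P_k+F_k$ with $P_k$ ample and $F_k\ge0$, such that
\[
P_k^n\to\vol(D),\qquad (F_k+K_{\W_k/\Y})\cdot P_k^{n-1}\to0.
\]
They may be taken to be log resolutions of any given divisor.
\end{lemma}

\begin{proof}
Let $(Y,\Delta)$ be the coarse klt pair. We omit pullbacks. Choose $Q$ such that $Q$ and $Q-K_Y-\Delta$ are ample, and $0<\kappa<1$ with $A\ge2\kappa$ on all divisors. By Fujita approximation and the continuous differentiability of the volume \cite{BFJ09}, for small $\e$ there is an ample $P'\le D-\e Q$ on a log resolution $Y'$ with
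\[
(P')^n+n\e(P')^{n-1}\cdot Q\ge\vol(D)-o(\e).
\]
Put $P''=P'+\e Q$, so that $(P'')^n\ge\vol(D)-o(\e)$. Let $R=\sum(A(E)-\kappa)E$, summed over the exceptional divisors of $Y'\to Y$.

The divisor $(P''+\e R)/\e$ is a klt log canonical divisor plus an ample divisor. By \cite{BCHM10} it has a Zariski decomposition on a higher model, with positive part $P$ pulled back from its ample model. We have $P''\le P$ because $P''$ is nef, and $P\le D$ by the negativity lemma over $Y$. Hence
\[
\e R\cdot P^{n-1}=P^n-P''\cdot P^{n-1}\le\vol(D)-(P'')^n=o(\e).
\]
Also $P^n\to\vol(D)$, so $(D-P)\cdot P^{n-1}\to0$ by \cite[Theorem 4.1]{BDPP13}.

Take a representable resolution $\W\to\Y$ dominating this model. Divisors exceptional over $Y'$ have degree zero against $P^{n-1}$. The coefficient of any other exceptional divisor $E$ in $K_{\W/\Y}\ge0$ is at most $A(E)\le2(A(E)-\kappa)$. So $K_{\W/\Y}\cdot P^{n-1}\to0$. Finally, perturb the nef and big divisor $P$ to an ample one.
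\end{proof}

\subsection{A Monge--Amp\`ere estimate}

\begin{proposition}\label{prop:MA}
Let $\Y$ be a projective orbifold and $0\neq\xi\in H^0(\Y,\bigwedge^rT_\Y\otimes\OO(M))$. Let $\Gamma,G\ge0$, where $\Gamma$ has simple normal crossings and coefficients less than $1$. Assume that $H=K_\Y+\Gamma-G$ is ample. Then $M+\Gamma$ is pseudo-effective, and $\sigma_E(M+\Gamma)\le w(E)+\ord_EG$ for every divisor $E$ over $\Y$.
\end{proposition}

\begin{proof}
Regard $\xi$ as a section $\nu$ of $\Omega^q_\Y\otimes\OO(N)$, where $q=n-r$. Its logarithmic order along $E$ is $w(E)$, and $M+\Gamma=N+H+G$. The case $q=0$ is clear, so let $q>0$.

We write metrics additively, as weights, and normalise $dd^c$ so that $\Ric\omega=-dd^c\log\omega^n$. Bounds on weights refer to fixed smooth weights on $\Y$. Let $Q$ be an ample divisor such that $D=M+\Gamma+Q$ is big. Fix $0<\beta<1$ with $H-\beta D$ ample, and a smooth positively curved weight $\psi$ on $H-\beta D$. Let $\psi_Q$ be a smooth positively curved weight on $Q$ plus $\delta\sum|s_i|^{2\delta}$, where the $s_i$ define the components of $\Gamma$. For small $\delta$, the current $\theta=dd^c\psi_Q$ dominates a K\"ahler form, and $\theta^n$ dominates $|s_\Gamma|^{-2}$ times a volume form.

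\emph{Step 1: the equation.} Take $\pi^*D=P+F$ on $\W$ from Lemma \ref{lem:fujita}, omitting the index $k$. Put $R=K_{\W/\Y}$. For each component $\{s=0\}$ of $F+G+R+\Gamma$ on $\W$, replace $\log|s|^2$ by $\chi(\log|s|^2)$. Here $\chi$ is smooth and convex, constant near $-\infty$, and the identity on $[\log\eta,\infty)$. This gives smooth weights $f,g,\rho,\gamma$ on $F,G,R,\Gamma$. They agree with the divisorial weights outside $O=\bigcup\{|s|^2<\eta\}$. Their curvatures are at least $-e$, where $e$ is the indicator function of $O$ times a K\"ahler form independent of $\eta$.

By the Aubin--Yau theorem \cite{Yau78}, which holds on orbifolds, there is a smooth weight $\varphi$ on $P$ such that $\omega=dd^c\varphi$ is K\"ahler and
\begin{equation}\label{eq:MA}
\omega^n=\exp\bigl(\beta(\varphi+f)+\psi+g+\rho-\gamma\bigr).
\end{equation}
The coefficients of $R-\pi^*\Gamma$ exceed $-1$. So for fixed $k$ the densities $e^{\beta f+g+\rho-\gamma}$ are bounded in some $L^p$ with $p>1$, and have a non-zero limit as $\eta\to0$. Thus $\varphi$ is bounded independently of $\eta$ \cite{EGZ09}. The Chern--Levine--Nirenberg inequality then shows that $\int e\wedge\omega^{n-1}$ and $\int_O\omega^n$ tend to $0$ with $\eta$. For each $k$, choose $\eta$ so small that these integrals and the volume of $\pi(O)$ tend to $0$ as $k\to\infty$.

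\emph{Step 2: the Bochner formula.} Since $N+(H-\beta D)+Q+G=(1-\beta)D$, the expression
\[
u=\log|\nu|^2_\omega+\psi+\psi_Q+g-(1-\beta)(\varphi+f)
\]
is a global function on $\W$. By \eqref{eq:MA}, $\Ric\omega\ge-\alpha$, where
\[
\alpha=\beta\omega+dd^c(\psi+\beta f+g+\rho)+4e\ge0.
\]
The Bochner formula gives $\tr_\omega dd^c\log|\nu|_\omega^2\ge-\tr_\omega\alpha$ in a local frame of $N$. Hence, as distributions,
\begin{equation}\label{eq:bochner}
\tr_\omega dd^cu\ge\tr_\omega\theta-n-\tr_\omega\Xi,\qquad \Xi:=dd^c(f+\rho)+4e\ge0.
\end{equation}
By Lemma \ref{lem:fujita}, $\int\Xi\wedge\omega^{n-1}\to0$.

Integrating \eqref{eq:bochner} gives $Q\cdot P^{n-1}\le P^n+o(1)$. The Hodge inequality then gives $\vol(D)\ge Q^n$. Applying this to $sQ$, we see that the set of $s>0$ for which $M+\Gamma+sQ$ is big is closed in $(0,\infty)$. It is also open and non-empty. So $M+\Gamma$ is pseudo-effective.

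\emph{Step 3: a bound in measure.} Consider a point outside $O$ where $\tr_\omega\theta\le n+1$. There $\omega\ge\theta/(n+1)$. So $|\nu|_\omega$ is bounded above, and \eqref{eq:MA} bounds $\varphi+f$ from below. Thus $u\le C_0$ at such points, with $C_0$ independent of $k$. Integrating the Laplacian of $\max(u,C_0)$ and using \eqref{eq:bochner}, we get
\begin{equation}\label{eq:measure}
\int_{\{u>C_0\}\setminus O}\omega^n\le n\int_O\omega^n+n\int\Xi\wedge\omega^{n-1}\longrightarrow0.
\end{equation}
The weight $\Phi_k=\varphi+\log|s_F|^2$ descends to a plurisubharmonic weight on $D$ over $\Y$. Outside $O$ we have $\omega=dd^c\Phi_k$ and $\omega^n=e^{\beta\Phi_k+\psi}|s_G|^2|s_\Gamma|^{-2}$. The mass of this measure outside $O$ tends to $\vol(D)$. By compactness of normalised plurisubharmonic weights, the $\Phi_k$ are bounded above and bounded in $L^1$. So \eqref{eq:measure} shows that
\begin{equation}\label{eq:bound}
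|\nu|^2_{dd^c\Phi_k}\,|s_G|^2\le Ce^{(1-\beta)\Phi_k}
\end{equation}
outside a subset of $\Y$ whose volume tends to zero.

\emph{Step 4: orders of vanishing.} Work in a polydisc around a general point of $E=\{x_1=0\}$ on a smooth model, and put $\sigma=\sigma_E(D)$. Every plurisubharmonic weight on $D$ has Lelong number at least $\sigma$ along $E$ \cite{Bou04}. Hence $\Phi_k\le\sigma\log|x_1|^2+C$. Let $h_k$ be the trace of $dd^c\Phi_k$ in the frame $x_1\partial_{x_1},\partial_{x_2},\dots,\partial_{x_n}$. Where \eqref{eq:bound} holds, the inequality $|\nu|^2\ge c\,h_k^{-q}|x_1|^{2w(E)}$ gives
\[
h_k\ge c'|x_1|^{2b},\qquad b=\bigl(w(E)+\ord_EG-(1-\beta)\sigma\bigr)/q.
\]
For $\tau>0$ the function $|x_1|^{2\tau}+\sum_{i>1}|x_i|^2$ is bounded and plurisubharmonic. Wedging $dd^c\Phi_k$ with the $(n-1)$-st power of its curvature, the Chern--Levine--Nirenberg inequality bounds $\int h_k|x_1|^{2\tau-2}\,dV$ independently of $k$. By Fatou's lemma, $|x_1|^{2b+2\tau-2}$ is integrable for every $\tau>0$. So $b\ge0$. Now let $\beta\to0$ and then $Q\to0$.
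\end{proof}

\subsection{The general statement}

\begin{theorem}\label{thm:positivity}
Let $(M,\xi)$ be a Pfaff field on an orbifold pair $(X,\Delta)$, projective over $U$. Let $\Gamma,G\ge0$ be $\R$-Cartier. Assume that $(X,\Delta+\Gamma)$ is lc and that $H=K_X+\Delta+\Gamma-G$ is nef over $U$. Then $M+\Gamma$ is pseudo-effective over $U$, and
\[
\sigma_v(M+\Gamma)\le w(v)+v(G)
\]
for every quasi-monomial valuation $v$.
\end{theorem}

\begin{proof}
The function $\sigma_v$ is concave, hence continuous, in the interior of each cone of monomial valuations. So we may take $v$ divisorial.

Pass to the transform on a log resolution $Y$. Let $\Gamma_Y$ be the strict transform, and let $G_Y=\mu^*G+\sum A_{X,\Delta+\Gamma}(E)E$. The hypotheses are preserved. We have $M_Y+\Gamma_Y=\mu^*(M+\Gamma)+C$ with $C$ exceptional, and
\[
w_Y(v)+v(G_Y)-v(C)=w(v)+v(G).
\]
By \eqref{eq:push} we may therefore assume that $(X,\Delta+\Gamma)$ is log smooth.

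Add to both $H$ and $\Gamma$ a general member of a small relatively ample class plus a large ample class from $U$. Then $H$ extends to a nef divisor on a log smooth compactification over a projective $\bar U$, where $\bar U\setminus U$ supports an effective Cartier divisor $D_\infty$. Extend $\xi$ by allowing poles at infinity. Choose an ample $Q$ on $\bar U$ with $Q+lD_\infty$ very ample. Add the pullbacks of $Q$, of $lD_\infty$ and of a general member of $|Q+lD_\infty|$ to $H$, $G$ and $\Gamma$ respectively. For $l\gg0$ this makes $G$ effective at infinity. So we may assume that $U$ is a point.

The torus bundle extends over the root stack. Compactify it to a $(\PP^1)^c$-bundle and add the toric boundary to $\lfloor\Delta\rfloor$, obtaining a reduced divisor $\Sigma$. All divisors in the statement pull back, so we may work on this projective orbifold. Take $m$-th roots along $\Sigma$. Then $\xi$ is a regular multivector with values in $M$, and $w(v)$ changes by $v(\Sigma)/m$. Replace $\Gamma$ by $(1-1/m)\Gamma$ plus a small general ample divisor. For $m\gg0$ the new $H$ is ample and Proposition \ref{prop:MA} applies. Let all the perturbations tend to zero.
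\end{proof}

\begin{corollary}\label{cor:lc}
\begin{enumerate}
\item If $(X,\Delta)$ is lc, then $a\le A$ for every Pfaff field.
\item If $L_\e$ is lc for some $0<\e<1$, then $(X,\Delta)$ is lc, and all the $a_j$ vanish on its lc places.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem \ref{thm:positivity} with $U=X$ and $\Gamma=G=0$.

For (2), suppose that $(X,\Delta)$ is not lc. Let $Y$ be a $\Q$-factorial dlt modification of its lc modification \cite{OX12}. Then $K_Y+\Delta_Y$ is nef over $X$, and some exceptional divisor $E$ has $A(E)<0$. By \eqref{eq:push} and Theorem \ref{thm:positivity} over $X$,
\[
a_j(E)\le\sigma_E(M_{j,Y})\le w_{j,Y}(E)=0.
\]
So $a_{L_\e}(E)<0$, a contradiction. The last claim follows from (1).
\end{proof}

\section{Ample models of adjoint structures}\label{sec:ample}

In this section $(X,\Delta)$ is a klt orbifold pair, projective over $U$, and $\Lambda=L_\e+B$ is uniformly klt, with $0<\e<1$ and $B\ge0$. We call a divisor \emph{ordinary} if it is $\R$-linearly equivalent over $U$ to $K_X+\Delta+\Gamma$, with $\Gamma\ge0$ and $(X,\Delta+\Gamma)$ klt.

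\begin{lemma}\label{lem:step}
If $B$ is big over $U$, and $H$ is ordinary and nef over $U$, then $\Lambda+(1-\e)H$ is ordinary.
\end{lemma}

\begin{proof}
Write $B\sim_{\R,U}B'+P$ with $P$ ample, $B'\ge0$ and $L_\e+B'$ uniformly klt. By Theorem \ref{thm:positivity} and Lemma \ref{lem:uniform}, there are effective $D_j\sim_{\R,U}N_j+H+P/(1-\e)$ with $\ord_ED_j\le w_j(E)+\eta A(E)$ for all $E$. Put $\Gamma=B'+(1-\e)\sum t_jD_j$. Then $K_X+\Delta+\Gamma\sim_{\R,U}\Lambda+(1-\e)H$, and
\[
A_{X,\Delta+\Gamma}\ge a_{L_\e+B'}-\eta A>0
\]
for small $\eta$.
\end{proof}

\begin{corollary}\label{cor:FT}
If $B$ is big over $U$ and $\Lambda\equiv_U0$, then $X$ is of Fano type over $U$.
\end{corollary}

\begin{proof}
Start from an ample ordinary divisor $H$. By induction, $(1-\e)^kH$ is numerically equivalent to an ordinary divisor. Apply Lemma \ref{lem:step} once more, with a fixed small ample divisor removed from $B$. For $k\gg0$ the result is ordinary and anti-ample.
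\end{proof}

Let $P$ be ample and put $\Lambda(\lambda)=\Lambda+\lambda P$. We will use the identity
\begin{equation}\label{eq:iterate}
\Lambda(\mu)+(1-\e)\,\e^{-1}\Lambda(\lambda)=\e^{-1}\Lambda(\lambda'),\qquad\lambda'=\e\mu+(1-\e)\lambda .
\end{equation}

\begin{theorem}\label{thm:ample}
If $\Lambda$ is big over $U$, there is a $\Lambda$-non-positive birational contraction $X\dashrightarrow X^{\mathrm{amp}}$ over $U$ such that the pushforward of $\Lambda$ is ample over $U$.
\end{theorem}

\begin{proof}
We may assume that $X$ is $\Q$-factorial. Write $\Lambda\sim_{\R,U}P_1+B_1$ with $P_1$ ample and $B_1\ge0$. Replacing $B$ by $B+\eta B_1$ for small $\eta$, it suffices to treat $\Lambda(1)$, where $P=\eta P_1$. For some $\lambda_0\gg0$, the divisor $\e^{-1}\Lambda(\lambda_0)$ is ample and ordinary. Choose $P\ge0$ general, so that $\Lambda(\lambda_0)$ is uniformly klt.

Let $1<\lambda\le\lambda_0$. Suppose that $X\dashrightarrow X'$ is a $\Lambda(\lambda)$-non-positive birational contraction to a $\Q$-factorial variety on which $\e^{-1}\Lambda'(\lambda)$ is nef and ordinary. Since $P$ is ample, the negativity lemma shows that this map is $\Lambda(\mu)$-non-positive for all $0<\mu\le\lambda$. So $\Lambda'(\mu)$ is uniformly klt with big boundary. By Lemma \ref{lem:step} and \eqref{eq:iterate}, $\e^{-1}\Lambda'(\lambda')$ is ordinary. If $\lambda'\ge1$ it is big, so it has a good minimal model \cite{BCHM10}. This gives the same situation for $\lambda'$. After finitely many steps we reach $\lambda'=1$, and we pass to the ample model.
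\end{proof}

\section{Log canonical models of adjoint structures}\label{sec:lc}

In this section we make any adjoint structure lc by a birational modification. Until Subsection \ref{sec:construction}, $X\to Z$ is a projective contraction and we work over the generic point of $Z$. Thus we consider only divisors dominating $Z$, and we shrink $Z$ freely.

\subsection{Divisors computing thresholds}

\begin{proposition}\label{prop:attain}
Let $(X,\Delta)$ be $\Q$-factorial and klt, and write $a=a_{L+B}$. Suppose that $\inf_Ea(E)/A(E)=-1/c<0$. Then the infimum is attained, and the centres of the minimising divisors form a closed set with a minimiser centred at each of its generic points. Every exceptional minimiser is the only exceptional divisor of a projective birational morphism $X'\to X$, where $X'$ is $\Q$-factorial and is klt together with the strict transform of $\Delta$.
\end{proposition}

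\begin{proof}
By (P2), $-a\le\ord D_0$ for some $D_0\ge0$; in particular the infimum is always finite. Choose an ample $P_0$ with $K_X+\Delta+P_0$ ample. Then choose a Cartier divisor $P$ such that $P-cD_0$ and $P/c-L-B-P_0$ are ample. Let $\mathcal E$ be the set of divisors with $a(E)\le-A(E)/2c$. On the generic fibre consider the graded linear series
\[
V_m=\{s\in H^0(mP)\mid\ord_Es\ge-mc\,a(E)\text{ for all }E\in\mathcal E\},
\]
and put $s(v)=\lim v(V_m)/m$. For a finite subset $\mathcal E'\subset\mathcal E$, define $V'_\bullet$ and $s'(v)$ in the same way.

\emph{Claim: $s(v)=\sup_{\mathcal E'}s'(v)$.} Fix a resolution $Y_0$. As in Lemma \ref{lem:uniform}, there is a divisor $Q$ on $Y_0$, independent of $m$ and $\mathcal E'$, such that the $m$-th asymptotic multiplier ideal of $V'_\bullet$, twisted by $mP+Q$, is globally generated. Its sections have order at least $-mc\,a(E)-A_{Y_0}(E)$ along each $E\in\mathcal E'$, and one of them has $v$-value at most $ms'(v)$. The subspaces of $H^0(mP+Q)$ defined by these order conditions stabilise as $\mathcal E'$ grows. So one section satisfies them for all $E\in\mathcal E$ and has $v$-value at most $m\sup s'(v)$. On $\mathcal E$, the function $A_{Y_0}$ is bounded by a multiple of $\ord D_0$. Multiplying by a fixed section of $lP-Q$, for some $l\gg0$, therefore gives an element of $V_{m+l}$. Letting $m\to\infty$ proves the claim.

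Let $\gamma$ be the log canonical threshold of $V_\bullet$ on $(X,\Delta)$. Since $s\ge-ca$ on $\mathcal E$, we have $\gamma\le1$. By \cite[Theorem 1.1]{Xu20}, the threshold of a graded sequence of ideals on a klt pair is computed by a quasi-monomial valuation. Let $v$ be any such valuation, so that $A(v)=\gamma s(v)$.

Fix $\gamma'<\gamma$ and a finite $\mathcal E'$. General members of $V_m$ and of multiples of $P_0$ give $\Gamma\sim_\R\gamma'P+P_0$ such that $(X,\Delta+\Gamma)$ is klt and $\ord_E\Gamma\ge-\gamma'c\,a(E)$ on $\mathcal E$. Take a log resolution $\mu\colon Y\to X$ containing $\mathcal E'$. Transform along the union $\Sigma$ of $\mathcal E'$ and the exceptional divisors. Let $\Gamma_Y$ be the part of $\mu^*\Gamma$ outside $\Sigma$, and set
\[
G=\sum_{E\subset\Sigma}A_{X,\Delta+\Gamma}(E)E,\qquad C=\mu^*B+\sum_{E\subset\Sigma}\bigl(\ord_E\Gamma-a_L(E)\bigr)E.
\]
Then $K_Y+\Delta_Y+\Gamma_Y-G$ is nef, and $L_Y+\Gamma_Y+C=\mu^*(L+B+\Gamma)$. Apply Theorem \ref{thm:positivity} to each $M_{j,Y}$ and take the weighted sum. This gives
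\[
\sigma_v(L_Y+\Gamma_Y)+v(C)\le\sum t_jw_{j,Y}(v)+v(G)+v(C)=A(v)-a(v).
\]
Moreover $\mu_*C\ge0$, and $\ord_EC\ge-(\gamma'c+1)a(E)$ for $E\in\mathcal E'$. So after adding the ample class $P/c-L-B-P_0$, effective divisors near $L_Y+\Gamma_Y$ give members of $(\gamma'+1/c)P$ satisfying the conditions that define $V'_\bullet$. Hence $(\gamma'+1/c)s'(v)\le A(v)-a(v)$.

Let $\gamma'\to\gamma$ and use the claim. We obtain
\[
s(v)\le-c\,a(v)\le A(v)=\gamma s(v).
\]
So $\gamma=1$ and $v$ is a minimiser. By (P3), $v$ is interior to a rational cone on which $a+A/c\ge0$ is linear. This function vanishes on the whole cone, which gives a divisorial minimiser with the same centre as $v$.

Every minimiser $E$ has $s(E)\ge A(E)$, so it is centred in the closed set where $V_\bullet$ has threshold $1$. Localising at a generic point of this set before applying Xu's theorem gives a minimiser centred there. Finally, $A_{X,\Delta+\Gamma}(E)\le(1-\gamma')A(E)<1$ for $\gamma'$ close to $1$. So $E$ can be extracted by \cite[Corollary 1.4.3]{BCHM10}.
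\end{proof}

As $X$ is $\Q$-factorial, $-E$ is ample over $X$ and $E$ is the full preimage of its centre.

\subsection{Adjunction}

\begin{lemma}\label{lem:adjunction}
Suppose that $L_\e$ is lc, with $0<\e<1$. Let $S$ be the normalisation of a component $E$ of $\lfloor\Delta\rfloor$, and let $\Delta_S$ be the different. Then $(S,\Delta_S)$ is an orbifold pair, the $M_j|_S$ are the divisors of Pfaff fields on it, and $(L|_S)_\e$ is lc.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:lc}, $(X,\Delta)$ is lc and $a_j(E)=0$. By (P6), the restrictions of the $\xi_j$ satisfy $a_{j,S}(F)=a_j(v_k)$, and likewise $A_{S,\Delta_S}(F)=A(v_k)$. This gives the inequality for log discrepancies.

It remains to check integrality and regularity along a prime divisor $F\subset S$. If $F$ has coefficient $1$ in $\Delta_S$, then $v_k$ is an lc place. So $a_{j,S}(F)=0$, which gives both. Otherwise, the classification of plt surface pairs shows that near a general point of $F$, the stack $\X$ extends to a smooth stack on which the preimage $\mathcal S$ of $E$ is smooth. The stack $\mathcal S$ is the root stack of $S$ of some order $m$ along $F$, and $F$ has coefficient $1-1/m$ in $\Delta_S$. The bundles $\mathcal P$ and $\OO(M_j)$ and the section $\xi_j$ extend across codimension two. Finally, invariant logarithmic vector fields on $\mathcal P$ restrict to invariant vector fields on the fibre product of $\mathcal P|_{\mathcal S}$ with the punctured normal bundle of $\mathcal S$.
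\end{proof}

\subsection{A gap theorem}
Fix the weights $t_j$. Let $\rho_0$ be the least positive number of the form $\sum t_jk_j$ with integers $k_j\ge-1$.

\begin{theorem}\label{thm:gap}
For every $d$ there is $\e_d\in(0,1)$, depending only on $d$ and the weights, with the following properties. Suppose that $\dim X-\dim Z\le d$ and that $L_{\e_d}$ is lc.
\begin{enumerate}
\item If $(X,\Delta)$ is klt, then $L$ is lc.
\item If $\dim X>\dim Z$, $H=-(K_X+\Delta)$ is ample over $Z$, and $L\equiv_Z\rho H$ with $\rho>0$, then $\rho>\e_d$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary \ref{cor:lc}, both statements persist when $\e_d$ decreases. We use induction on $d$, the case $d=0$ being empty. We may assume $\dim X-\dim Z=d$. Fix $\delta>0$ with $2\delta/(1-\delta)<\min\{\rho_0,\e_{d-1}\}$, and assume that $L_\delta$ is lc.

\emph{Proof of (1).} We may assume that $X$ is $\Q$-factorial. If $L$ is not lc, Proposition \ref{prop:attain} gives a minimiser $E$ with $a_L(E)=-\rho A(E)$, where $0<\rho\le\delta/(1-\delta)$. By (P1) and the choice of $\delta$, the divisor $E$ is exceptional. Extract it, and put $\e=\rho/(1+\rho)$. The transform $L'_\e$ is the pullback of $L_\e$, so it is lc. Over $X$, the divisor $-(K_{X'}+\Delta')\equiv-A(E)E$ is ample and $L'\equiv-\rho(K_{X'}+\Delta')$. By Lemma \ref{lem:adjunction}, the normalisation of $E$ over its centre contradicts (2) for $d-1$.

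\emph{Proof of (2).} We assume $\rho\le\delta/2$ and bound $\rho$ from below. Generically finite base changes of $Z$ are harmless.

\emph{Step 1: $(X,\Delta)$ is klt, and its geometric generic fibre has $\alpha$-invariant at least $\delta^2$.} Suppose not. We first construct a $\Q$-factorial model $X'$, a component $E$ of $\lfloor\Delta'\rfloor$, a divisor $0\le\Theta\equiv H$ and a number $0\le c<\delta^2$. Writing $\Theta'$ for the pullback of $\Theta$ with $E$ removed, they will satisfy:
\begin{itemize}
\item $L'_\delta+c\Theta'$ is lc and anti-nef;
\item $0\le a_L(E)\le A(E)\le\delta\ord_E\Theta$;
\item a $(-E)$-MMP over $Z$ ends with a Mori fibre space.
\end{itemize}
Note that $L_\delta+c\Theta\equiv((1-\delta)\rho-\delta+c)H$ is anti-ample on $X$.

If $(X,\Delta)$ is not klt, take a dlt modification, any component $E$ of $\lfloor\Delta'\rfloor$, a general $\Theta$ and $c=0$. All transforms are pullbacks by Corollary \ref{cor:lc}. The MMP is that of $K_{X'}+\Delta'+\Theta'-\eta E\equiv-\eta E$.

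If $(X,\Delta)$ is klt, then $L$ is lc by (1). Choose $\Theta$ with log canonical threshold less than $\delta^2$. Since $a_L\le A$, the largest $c$ for which $L_\delta+c\Theta$ is lc is less than $\delta^2$. For $B=c\Theta/(1-\delta)$, the infimum of $a_{L+B}/A$ is then $-\delta/(1-\delta)$. Apply Proposition \ref{prop:attain} on a small $\Q$-factorialisation. It gives $E$ with
\[
(1-\delta)a_L(E)+\delta A(E)=c\ord_E\Theta .
\]
Extract $E$ if necessary and transform along it. This gives the first two properties. For the third, take a small $\zeta>0$ and a general ample $\Theta_0$ such that
\[
(1-\zeta)(L_\delta+c\Theta)+\zeta(K_X+\Delta)+\Theta_0\equiv0.
\]
Its pullback is uniformly klt on $(X',\Delta'-E)$, with boundary
\[
(1-\zeta)(\delta E+c\Theta')+\zeta(1-A(E))E+\Theta_0.
\]
This boundary is effective and big. So $X'$ is of Fano type by Corollary \ref{cor:FT}, and the MMP exists.

Let $X''\to Z'$ be the Mori fibre space. The divisor $E$ is ample over $Z'$. By the first property and the negativity lemma, $L''_\delta$ is lc. Over $Z'$, the pushforward of $H$ is numerically $hE$, with $h>0$ and $h\ge\ord_E\Theta$. So $H''=-(K_{X''}+\Delta'')\equiv(h-A(E))E$ is ample, and $L''\equiv\rho''H''$ with
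\[
0<\rho''=\frac{\rho h+a_L(E)}{h-A(E)}\le\frac{2\delta}{1-\delta}.
\]
If the fibres have dimension at least two, adjunction to $E$ contradicts (2) for $d-1$. Otherwise the general fibre is $\PP^1$, with boundary $p_1+(1-1/m)p_2$ for some $m\ge1$. Then $\deg H''=1/m$ and $\deg M_j''\in\frac1m\Z$. By Theorem \ref{thm:positivity}, $\deg(M''_j+H'')\ge0$. So $\rho''\ge\rho_0$, again a contradiction.

\emph{Step 2: the volume of $H$ on the generic fibre is bounded below.} By \cite[Theorem 1.7]{Bir19} there are $l=l(d)$ and $\Gamma\ge\Delta$ with $(X,\Gamma)$ lc and $l(K_X+\Gamma)\sim0$. The lc places of $(X,\Gamma)$ are the monomial divisors on the strata of a dlt model. By (P3), their cones have a rational subdivision on which the coefficient ideals of all the $\xi_j$ take linear values. Extract the rays of this subdivision on a $\Q$-factorial model $X'$, which is of Fano type, and transform along them. Let $\Gamma'\ge\Delta'$ be the crepant boundary.

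Apply Theorem \ref{thm:positivity} with the divisor $\Gamma'-\Delta'$. It shows that each $N_j'$ is pseudo-effective, and that $N'=\sum N'_j$ satisfies $\sigma_v(N')\le\sum w'_j(v)$. The divisor $\sum t_jN_j'\equiv L'+\Gamma'-\Delta'$ is big, because $L$ is ample and lc. So $N'$ is big.

Let $P$ be the nef part of $N'$, given by a minimal model. The function
\[
\sum w_j'(v)-\sigma_v(N')\ge0
\]
is convex on each cone of the subdivision and vanishes on its rays. So it vanishes on all lc places of $(X,\Gamma)$. At such a place $E$ we get $\ord_EP=\sum(\ord_EN'_j-w'_j(E))$. Each summand is an integer: it equals $-\ell_E(\xi_j)-\ord_E\Omega-1$, where $\Omega$ is the rational top form defining $K_X$. A prime divisor $E\subset X$ which is not an lc place has $m_E\le l$. Hence $l!\,P$ is a nef and big integral divisor on a dlt modification $X''$ of the minimal model.

The variety $X''$ is $1/l$-lc. Indeed, a divisor of smaller log discrepancy would be an lc place of the dlt pair, and so would be centred in the smooth locus. Also $-K_{X''}$ is pseudo-effective. By \cite[Theorem 1.1]{Bir23}, if $D$ is a nef and big integral divisor on an $\e$-lc variety and $D-K$ is pseudo-effective, then a multiple of $D$ depending only on $\e$ and the dimension defines a birational map. So $\vol(N')=\vol(P)$ is bounded below. Now $N'_j$ is at most the pullback of $N_j$, and $\sum t_jN_j\equiv(1+\rho)H$. This bounds $\vol(H)$ from below.

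\emph{Step 3: conclusion.} On a klt log Fano pair of dimension $d$, normalised volumes are at least $\alpha^d\vol(H)$ \cite[Theorem D]{BJ20}, and they are at most $d^d$ times the minimal log discrepancy \cite[Theorem 6.13]{LLX20}. By Steps 1 and 2, the geometric generic fibres are therefore $\kappa$-lc pairs for a fixed $\kappa>0$. So they are bounded \cite[Theorem 1.1]{Bir21}, and so are the $m_E$. Cut by a complete intersection curve from a bounded very ample system. The degrees of $H$ and of the $N_j$ are non-negative with bounded denominators, and that of $H$ is positive and bounded. The relation $\sum t_jN_j\equiv(1+\rho)H$ now leaves finitely many values for $\rho$.
\end{proof}

\subsection{Construction of the models}\label{sec:construction}

\begin{theorem}\label{thm:lcmodel}
Let $X$ be quasi-projective, $\Q$-factorial and klt. Let $L$ be an adjoint structure on $(X,0)$ with $a_L\ge0$ on the prime divisors of $X$. There is a projective birational morphism $\mu\colon Y\to X$, with $Y$ $\Q$-factorial and klt, such that every exceptional divisor has $a_L(E)<0$ and
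\[
L_Y=\mu^*L+\sum a_L(E)E
\]
is lc.
\end{theorem}

\begin{proof}
After compactifying we may assume that $X$ is projective. Let $\e=\e(X)$ be the least number for which $L_\e$ is lc. If $\e>0$, let $W(X)$ be the union of the centres of the minimisers in Proposition \ref{prop:attain}. Extract a minimiser $E$ centred on a component of $W(X)$, and regard the transform $L'$ as a structure on $(X',0)$. Then $L'_\e$ is the pullback of $L_\e$ minus $\e E$. So $\e(X')\le\e(X)$. If equality holds, the minimisers for $X'$ are those for $X$ whose centres are not contained in the centre of $E$. Then $W(X')$ has fewer components than $W(X)$.

Repeat this process. If it never stops, the numbers $\e(X_i)$ decrease to a limit $\e_\infty$ which they never reach. Apply Theorem \ref{thm:gap}(1), with $Z$ a point, to the structures $L_{\e_\infty}$ on the $X_i$. These have fixed weights, so they are lc for $i\gg0$. This contradicts $\e(X_i)>\e_\infty$.

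Each extraction only increases the function $a_L$. So every extracted divisor has negative log discrepancy for the original structure.
\end{proof}

\section{The moduli stack of stable foliated varieties}\label{sec:stack}

In this section we define the moduli problem and prove that it is separated. Families are treated as in \cite{AH11,Kol23,SSV25}.

\subsection{Stable families}

\begin{definition}\label{def:family}
A \emph{prestable family} over a scheme $T$ is a flat proper morphism $f\colon X\to T$, with a coherent sheaf $\M$ and a map $\xi\colon\Omega^r_{X/T}\to\M$, such that:
\begin{enumerate}
\item the geometric fibres are connected and slc of dimension $n$, and $\M$ is invertible away from a subset of codimension at least two in each fibre;
\item the reflexive hulls of all $\omega_{X/T}^{i}\otimes\M^{j}$ are flat and commute with base change, and locally on $T$ there is $m>0$ with $\omega_{X/T}^{[m]}$ and $\M^{[m]}$ invertible;
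\item $\xi$ is surjective at the generic points of every fibre, and where $f$ is smooth and $\xi$ is surjective, $\xi$ is the determinant of an involutive rank $r$ subbundle of $T_{X/T}$.
\end{enumerate}
On a fibre write $\M=\OO(K_\F)$. The family is \emph{$t$-stable} if on every geometric fibre $K^{[t]}_{X,\F}$ is ample, and its pullback to the normalisation with its conductor is an lc adjoint structure.
\end{definition}

Here $\xi$ is automatically logarithmic along the conductor. At a node $xy=0$, the section $\xi(dx\wedge\alpha)$ vanishes on the branch $x=0$, and hence on the double locus.

To study total spaces we use the following setting. Let $f\colon X\to T$ be projective and surjective, with $X$ normal and $T$ smooth, such that $f^*D$ is reduced for every reduced divisor $D$. Let $\Sigma$ be a reduced horizontal divisor. Let $(M,\xi)$ be a Pfaff field on $(X,\Sigma)$, with $c=0$, tangent to the fibres. The fibration defines a second Pfaff field $(M_0,\xi_0)$, with $M_0=K_{X/T}+\Sigma$ and log discrepancy $a_0$. The \emph{relative structure} is
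\[
L=(1-t)M_0+tM.
\]
Logarithmic forms pull back to logarithmic forms. So for every simple normal crossing divisor $D\subset T$,
\begin{equation}\label{eq:relative}
A_{X,\Sigma+f^*D}\ge a_0,
\end{equation}
with equality on divisors that dominate $T$ or a component of $D$.

\begin{lemma}\label{lem:fibres}
Suppose that $L$ is lc.
\begin{enumerate}
\item The morphism $(X,\Sigma)\to T$ is locally stable, and $a_0\ge0$.
\item On the normalisation $S$ of a component of a fibre, $\xi$ is non-zero and $L|_S$ is lc.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\xi$ is logarithmic along $f^*D$. By \eqref{eq:relative} and Corollary \ref{cor:lc}, $(X,\Sigma+f^*D)$ is lc for all $D$ as above. This is equivalent to local stability, which includes flatness \cite[Theorem 4.54, Corollary 4.55]{Kol23}. Local stability is preserved by base change. Any vertical divisor over $X$ dominates a divisor on some smooth model of $T$. So the equality case of \eqref{eq:relative} gives $a_0\ge0$.

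For (2), blow up the point of $T$ under $S$. Since $f$ is generically smooth along $S$, this produces a divisor $E$ birational to $S\times\PP^{\dim T-1}$. It has $a_0(E)=0$, and $-a(E)$ is the order of vanishing of $\xi$ along $S$. So this order is zero. Both fields are tangent to the fibres, so their restrictions to $E$ are pulled back from $S$ and have no component in the new torus direction. Now apply (P6) to $F\times\PP^{\dim T-1}$, for each divisor $F$ over $S$.
\end{proof}

\begin{lemma}\label{lem:inversion}
Suppose that $(X,\Sigma)\to T$ is locally stable, $T$ is a curve, and the conclusion of Lemma \ref{lem:fibres}(2) holds for the fibre over $0\in T$. Then $L$ is lc over a neighbourhood of $0$.
\end{lemma}

\begin{proof}
Let $X'$ be a $\Q$-factorial dlt modification of $(X,\Sigma)$. Its exceptional divisors are horizontal, and they have $a_L\le0$ by Corollary \ref{cor:lc}(1). Transform along them and along the prime divisors with $a_L<0$. Then apply Theorem \ref{thm:lcmodel}. We obtain $Y\to X'$ and an lc structure $L_Y=\mu^*L-G$, where $G\ge0$ contains the exceptional locus of $Y\to X'$. It suffices to show that $G$ misses the fibre over $0$.

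Suppose not. A fibre of $Y\to X'$ that meets $G$ lies in $\Supp G$. So $G$ meets the strict transform $S$ of a component of $X_0$. As $Y$ is $\Q$-factorial, they meet along a divisor $F$ on the normalisation of $S$.

Near the fibre, write $M_{0,Y}+f^*(K_T+0)=K_Y+\Delta_Y$. The divisor $\Delta_Y$ is reduced and contains $S+\Supp G$. By \eqref{eq:relative} and Corollary \ref{cor:lc}, $(Y,\Delta_Y)$ is lc. Two components of $\Delta_Y$ pass through the image of $F$, so $F$ has coefficient $1$ in the different. The valuations $v_k$ of (P6) are therefore lc places, and $a_{L_Y}(v_k)=0$. Hence
\[
a_{L|_S}(F)=a_L(v_k)=-v_k(G)<0,
\]
a contradiction.
\end{proof}

\subsection{Algebraicity and separatedness}

\begin{theorem}\label{thm:stack}
The stack $\MM_{n,r,t}$ of $t$-stable families is a separated Deligne--Mumford stack, locally of finite type over $\C$.
\end{theorem}

\begin{proof}
Locally on the base, a stable family is polarised by an invertible integral combination of $\omega_{X/T}$ and $\M$. Fixing this combination and the index $m$ gives open substacks which cover $\MM_{n,r,t}$. Polarised flat families with a flat coherent sheaf form an algebraic stack, locally of finite type and with affine diagonal. For fixed $m$, conditions (1) and (2) involve finitely many sheaves and are representable, as is the identification of the polarisation \cite{AH11,Kol23}. The maps $\xi$ form an affine scheme over the base. Generic surjectivity is an open condition, the Pl\"ucker and Frobenius equations are closed conditions, and ampleness is open.

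It remains to prove that log canonicity of the fibres is open in a prestable family. Consider a smooth irreducible base and normalise the total space. If the generic fibre is not lc, a divisor of negative log discrepancy spreads out to the general fibres. If it is lc, apply Theorem \ref{thm:lcmodel} on a resolution, after transforming along the exceptional divisors and those with $a_L<0$. This shows that $L$ is lc away from the centres of finitely many divisors with $a_L<0$. These are vertical, so the general fibres are lc by Lemma \ref{lem:fibres}. Thus the condition is constructible. It is stable under generisation by Lemma \ref{lem:inversion}, and hence open.

For separatedness, take two stable families over a smooth curve with an isomorphism away from a point $0$. Let $X_1,X_2$ be corresponding components of their normalisations, and let $p_1,p_2$ be the maps from a common resolution. Using the same rational multivectors on both sides,
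\[
p_1^*L_1-p_2^*L_2=\sum\bigl(a_{L_2}(E)-a_{L_1}(E)\bigr)E.
\]
Both structures are lc by Lemma \ref{lem:inversion}, and $a_{L_1}$ vanishes on the components of the central fibre of $X_1$. So this divisor has effective pushforward to $X_1$. By the negativity lemma it is effective, and by symmetry it is zero. Since the $L_i$ are relatively ample, $X_1\simeq X_2$.

The conductors are horizontal, so the gluing involutions agree. Hence the demi-normal total spaces are isomorphic \cite[Proposition 5.3]{Kol13}. The sheaves $\M$ are $S_2$, and they are identified outside codimension two by the given isomorphism and by $\xi$. So the isomorphism of families extends, uniquely. The diagonal is thus affine and proper, hence finite. In characteristic zero this makes the stack Deligne--Mumford.
\end{proof}

\section{Stable reduction}\label{sec:reduction}

In this section and the next, $t$ is irrational.

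\begin{theorem}\label{thm:reduction}
Let $(X_K,\F)$ be a klt $t$-stable foliated variety over a finitely generated field $K\supset\C$. There are a smooth projective variety $T$, with $\C(T)$ finite over $K$, and a $t$-stable family $f\colon X\to T$ whose generic fibre is the base change of $(X_K,\F)$. Moreover, $X$ is klt and the relative structure is lc.
\end{theorem}

\begin{proof}
\emph{Step 1: increasing the parameter.} By Proposition \ref{prop:attain} on a small $\Q$-factorialisation, the infimum of $A_{X_K,\F}/A_{X_K}$ is non-negative or rational. As $t$ is irrational, there is $t^+\in(t,1)$ for which $K^{[t^+]}_{X_K,\F}$ is still lc. Write $t=(1-\e)t^+$.

\emph{Step 2: a log canonical total space.} Extend a resolution of $X_K$ to a morphism of smooth projective varieties over a model $T_0$ of $K$. Consider the Pfaff fields of the fibration and of $\F$. Along horizontal divisors take the transforms from $X_K$, and along vertical divisors take them saturated. Apply Theorem \ref{thm:lcmodel} with weights $1-t^+$ and $t^+$. We obtain $Y\to T_0$, with $Y$ $\Q$-factorial and klt, on which
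\[
L^+=(1-t^+)M_0+t^+M
\]
is lc. Let $\Sigma$ be the sum of the horizontal divisors that are exceptional over $X_K$. Then $\xi_0$ is also a regular multivector with values in $M_0-\Sigma$.

\emph{Step 3: base change.} By flattening and Kawamata's covering trick, there is a generically finite $T\to T_0$, with $T$ smooth and projective, such that the normalised main component $f\colon W\to T$ of the base change is equidimensional and has reduced fibres over codimension one points. Pull back $M_0$, $M$ and $\Sigma$ to $W$. By (P4), the inequality $a_{L^+}\ge0$ persists.

Let $E\subset W$ be a vertical prime divisor. Then $f$ is smooth at its generic point, and the fibres of $f$ are finite over $Y$. So $\Omega^1_{W/T}$ is generated there by differentials of regular functions on $Y$. Evaluating $\xi$ and $\xi_0$ on these differentials gives
\[
a(E)\le0,\qquad a_0(E)+\ord_E\Sigma\le0.
\]
Since $a_{L^+}(E)\ge0$, the three numbers $a(E)$, $a_0(E)$ and $\ord_E\Sigma$ vanish. So on $W$ the divisor $M$ is integral, $\Sigma$ is reduced and horizontal, and $M_0=K_{W/T}+\Sigma$. By Lemma \ref{lem:fibres}, $(W,\Sigma)\to T$ is locally stable and $a_0\ge0$. In particular, the relative structure $L_W$ with parameter $t$ is lc.

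\emph{Step 4: the ample model.} Choose $0<\kappa<1$ below all log discrepancies of $X_K$. The pair $(W,(1-\kappa)\Sigma)$ is klt, because it is locally stable with klt generic fibre. So
\[
\Lambda=(1-\e)L^++\e\bigl(K_W+(1-\kappa)\Sigma\bigr)=L_W-\e\kappa\Sigma+\e f^*K_T
\]
is uniformly klt on $(W,0)$. On the generic fibre, $\Lambda$ is the pullback of $K^{[t]}_{X_K,\F}$ plus an exceptional divisor. Its coefficient along $E\subset\Sigma$ is at least $\e(A_{X_K}(E)-\kappa)\ge0$. So Theorem \ref{thm:ample} gives an ample model $X\to T$ with the required generic fibre.

On $X$, the divisor $L=(1-t)K_{X/T}+tM$ is $\R$-Cartier and relatively ample. Since $t$ is irrational, $K_X$ and $M$ are both $\Q$-Cartier. The map $W\dashrightarrow X$ is a $\Lambda$-non-positive birational contraction. So reduced divisors on $T$ have reduced pullback to $X$, and $L$ is lc. By Lemma \ref{lem:fibres}, $X\to T$ is locally stable, $\xi$ is non-zero on each component of each fibre, and the fibres are lc. As the generic fibre is klt, so is $X$.

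\emph{Step 5: the sheaves.} The sheaves $\OO_X(iK_{X/T}+jM)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM98}. So they are flat over $T$, with Cohen--Macaulay restrictions to the fibres. We must still check that $M$ is Cartier at a general point of the double locus of a fibre. There $f$ is \'etale locally $xy=g$, with $g$ a function on $T$. By Corollary \ref{cor:lc}, the log discrepancy of $\xi$ vanishes on the conductor of a branch. So there is a wedge $\alpha$ of forms chosen from $dx/x$ and the differentials of the other fibre coordinates, such that $\xi(\alpha)$ has order zero along that conductor. The form $\alpha$ is regular wherever $f$ is smooth, so $\xi(\alpha)$ is a section of $\OO_X(M)$. Its divisor is $\Q$-Cartier, and therefore misses the point. Thus $M$ is Cartier there. Integrability extends from the generic fibre, and the family is $t$-stable.
\end{proof}

\begin{corollary}\label{cor:proper}
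Every irreducible closed substack $\mathfrak N\subset\MM_{n,r,t}$ that meets the klt locus is proper.
\end{corollary}

\begin{proof}
The klt locus is open. So Theorem \ref{thm:reduction} gives a dominant morphism $T\to\mathfrak N$ from a projective variety. Its image is closed because $\mathfrak N$ is separated. So it is surjective, and $\mathfrak N$ is quasi-compact and universally closed.
\end{proof}

\section{Projectivity of the moduli spaces}\label{sec:projective}

In this section we prove semipositivity for the families of Theorem \ref{thm:reduction}, and deduce projectivity.

\subsection{Semipositivity}
Let $f\colon X\to T$ be such a family. After a finite base change we may assume that $T$ contains no rational curves. For this, take the fibre product of a finite map $T\to\PP^b$ with a general translate of a finite map from an abelian variety to $\PP^b$. It is smooth by Kleiman's theorem, and the relative structure stays lc by (P4).

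Put $L^s=(1-s)K_{X/T}+sM$. Choose $t_1\in(0,t)$ such that $L^s$ is $f$-ample for $s\in[t_1,t]$.

\begin{proposition}\label{prop:nef}
For $s\in[t_1,t]$ the divisor $L^s$ is nef. If $D$ is an integral combination of $K_{X/T}$ and $M$ such that $D-K_{X/T}$ is a positive multiple of $L^s$, then $f_*\OO_X(D)$ is a nef vector bundle.
\end{proposition}

\begin{proof}
The structure $L^s$ is lc, since $a_0\ge0$ and $L^t$ is lc. For small $\e$, the structure $\Lambda=(1-\e)L^s+\e K_X$ is uniformly klt and $f$-ample. Let $P$ be ample. For $\lambda\gg0$, the divisor $\e^{-1}\Lambda(\lambda)$ is nef and ordinary over a point. Whenever this holds, Lemma \ref{lem:step} and \eqref{eq:iterate} show that $\e^{-1}\Lambda(\lambda')$ is ordinary for $\lambda'=(1-\e/2)\lambda$. It is $f$-ample, and every rational curve in $X$ lies in a fibre. So it is nef by the cone theorem. Iterating shows that $\Lambda$ is nef. Now let $\e\to0$.

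For the second claim we use Viehweg's fibre product trick. By Kawamata--Viehweg vanishing and flatness, $V=f_*\OO_X(D)$ is locally free and commutes with base change. The $k$-fold fibre product of $X$ over $T$ is locally stable with klt generic fibre, so it is klt. The sum of the pullbacks of $D$ has direct image $V^{\otimes k}$. It differs from the relative canonical divisor by a nef and relatively ample divisor. Let $Q$ be very ample on $T$. Kawamata--Viehweg vanishing gives
\[
H^i(T,V^{\otimes k}\otimes\OO_T(K_T+lQ))=0\qquad\text{for }i,l>0.
\]
By Castelnuovo--Mumford regularity, $V^{\otimes k}\otimes\OO_T(K_T+(\dim T+1)Q)$ is globally generated for all $k$. So $V$ is nef.
\end{proof}

\subsection{An ample line bundle}

\begin{theorem}\label{thm:projective}
The closure $\mathfrak N$ of a finite type substack of the klt locus of $\MM_{n,r,t}$ is proper, and its coarse moduli space is projective.
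\end{theorem}

\begin{proof}
By Corollary \ref{cor:proper}, $\mathfrak N$ is proper and is covered by finitely many families as above. Choose one $t_1$ for all of them. The coarse space exists as a proper algebraic space by the Keel--Mori theorem. We adapt the proof of Koll\'ar's ampleness lemma \cite{Kol90}.

Let $\mathcal A$ be the line bundle given by a sufficiently divisible multiple of $L^s$, for a rational $s\in(t_1,t)$. For $d\gg0$ put
\[
V=f_*\mathcal A,\quad V'=f_*\mathcal A^d,\quad W=f_*(\mathcal A^{r+1}\otimes\M),\quad W'=f_*(\mathcal A^{r+1+d}\otimes\M).
\]
These are vector bundles on $\mathfrak N$, and they are nef by Proposition \ref{prop:nef}. Multiplication and $\xi$ give maps
\begin{equation}\label{eq:maps}
\Sym^dV\twoheadrightarrow V',\qquad\Sym^dV\otimes W\twoheadrightarrow W',\qquad\textstyle\bigwedge^{r+1}V\to W.
\end{equation}
At a point of $\mathfrak N$, the first kernel determines the fibre embedded by $\mathcal A$, and the second determines $\M$. The third map is non-zero and determines $\xi$, because $\bigwedge^{r+1}V$ generates $\Omega^r(r+1)$ on projective space. Rescaling $\xi$ does not change the isomorphism class.

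A power of $\lambda=\det V'\otimes\det W'\otimes\det W$ descends to the coarse space, and $\lambda$ is nef. By the Nakai--Moishezon criterion \cite[Theorem 3.11]{Kol90}, it suffices to show that $\lambda$ is big on every smooth projective variety $Z\to\mathfrak N$ that is generically finite onto its image in the coarse space.

Let $v$ and $w$ be the ranks of $V$ and $W$. Let $\pi\colon\mathbf P\to Z$ be the fibre product of the bundles of lines in $V^{\oplus v}$ and $W^{\oplus w}$. A general point of $\mathbf P$ is a pair of frames of $V$ and $W$, each up to a scalar. The tautological frames and \eqref{eq:maps} give generically surjective maps from trivial bundles to
\[
V'(d,0),\qquad W'(d,1),\qquad(\det W)(r+1,w-1).
\]
The last one comes from $\bigwedge^{r+1}V\otimes\bigwedge^{w-1}W\to\det W$. These maps define a rational map $g$ from $\mathbf P$ to a product of Grassmannians. It is given by sections of $\pi^*\lambda\otimes\OO(a,b)$, for some $a,b\ge0$.

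The value of $g$ at a general point determines the isomorphism class of the fibre. So $\C(Z)$ is algebraic over the function field of the image of $g$. Hence, for $Q$ ample on $Z$ and some $k>0$, the bundle $\pi^*(\lambda^k(-Q))\otimes\OO(ka,kb)$ has a non-zero section. Pushing forward gives a non-zero map
\[
\Sym^{ka}(V^{\oplus v})\otimes\Sym^{kb}(W^{\oplus w})\longrightarrow\lambda^k(-Q).
\]
The source is nef, so the target is pseudo-effective. Therefore $\lambda$ is big on $Z$.
\end{proof}

\end{document}
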